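# A dimension gap for expanding repellers in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Das and Simmons found a repeller in dimension three whose Hausdorff dimension exceeds the supremum of the dimensions of its invariant measures. They asked whether this can happen in dimension two. We show that it can. For every finite $r\ge1$ and every $\varepsilon>0$, some $C^r$ expanding map of $\mathbb T^2$ has a repeller, conjugate to a full shift, of dimension greater than $1/r-\varepsilon$, on which every invariant measure has dimension less than $\varepsilon$. We also construct a $C^r$ surface repeller whose box dimension does not exist, and a $C^\infty$ surface repeller with no ergodic measure of full dimension.

## 1. Introduction

A $C^1$ map $f$ of $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ is *expanding* if $\|Df\,v\|\ge\kappa\|v\|$ for some $\kappa>1$ and all tangent vectors $v$. A compact set $K=f(K)$ is a *repeller* if $K=\{z:f^nz\in U\text{ for all }n\ge0\}$ for some neighbourhood $U$ of $K$. It is a *full-shift repeller* if $f|_K$ is topologically conjugate to a one-sided full shift on finitely many symbols. Such a repeller is mixing and has the specification property. Put
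$$\dim_H\mu=\inf\{\dim_HE:\mu(E)=1\},\qquad \dim_DK=\sup_\mu\dim_H\mu,$$
where $\mu$ runs over the invariant probability measures on $K$. There is a *dimension gap* if $\dim_DK<\dim_HK$.

### Known results

The question whether every repeller carries an ergodic measure of full dimension goes back to the early 1990s; see [GP] and the history in [DS]. The answer is yes for smooth conformal repellers. Das and Simmons [DS] showed that it is no in every dimension $d\ge3$, by constructing self-affine sponges with a gap. In [DS, §9] they asked about dimension two. Can an expanding system with specification have a gap? Is the supremum attained? What happens without specification?

As far as I know, all previous results on these planar questions are positive.

- Measures of full dimension exist on the carpets of Bedford–McMullen, Lalley–Gatzouras [LG] and Barański [Bar], on invariant sets of diagonal toral endomorphisms [KP], and on certain nonlinear skew products [Lu].
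- Gatzouras and Peres [GP] excluded a gap for a large class of invariant sets of dominated product maps.
- Li, Pan, Tong and Xu [LPTX] recently treated $C^r$-generic surface repellers ($1<r\le\infty$), and all $C^{1+\alpha}$ surface repellers that are dominated and $su$-non-integrable. For these, the Hausdorff and box dimensions coincide and are approximated by dimensions of ergodic measures.

Jurga [J] constructed planar invariant sets whose box dimension does not exist, and asked whether a repeller can have this property. Banaji [Ban] recently gave strongly separated self-affine examples in dimensions $d\ge4$, and overlapping ones in dimension three.

### New results

For non-integer $r$, $C^r$ denotes the usual Hölder class.

**Theorem A.** Let $1\le r<\infty$ and $\varepsilon>0$. There is a $C^r$ expanding map of $\mathbb T^2$ with a full-shift repeller $K$ such that
$$\dim_DK<\varepsilon,\qquad \dim_HK>1/r-\varepsilon .$$

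**Theorem B.** Let $1\le r<\infty$ and $\varepsilon>0$. There is a $C^r$ expanding map of $\mathbb T^2$ with a full-shift repeller $K$ such that
$$\underline{\dim}_BK<\varepsilon,\qquad\overline{\dim}_BK>1-\varepsilon .$$

**Theorem C.** There are functions $\varphi\in C^\infty(\mathbb T)$, arbitrarily small in the $C^\infty$ topology, such that $f(x,y)=(3x-\varphi(y),\,9y)$ has a full-shift repeller $K$ with the following property. The supremum of the dimensions of ergodic measures on $K$ equals $\dim_HK=\log2/\log3$, and no ergodic measure attains it.

**Theorem D.** Let $0<\varepsilon<1$. There are real-analytic expanding circle maps $g_1,g_2$ and a compact set $Z=(g_1\times g_2)(Z)$ with $\dim_HZ>(2-\varepsilon)\dim_DZ$.

Theorems A, C and D answer the three planar questions in turn. Theorem B answers Jurga's question on surfaces, in every finite smoothness class. We do not decide whether a $C^\infty$ surface repeller or a planar self-affine set can have a gap.

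### The idea

The starting point is Barral and Feng's example of non-uniqueness [BF]. On a carpet, the dimension of a measure is a sum of two ratios, entropy over Lyapunov exponent, with *different denominators*. Barral and Feng control the shape of this sum by taking two classes of maps with very different contraction rates and treating the multiplicities as free parameters.

We also take two classes, each contracting a different coordinate strongly. The two denominators then act as nearly independent clocks, each advanced by one class. This alone gives Theorem D.

For Theorem A we perturb this carpet, so that the information in a long run of letters of one class appears early, in compressed form. Invariant measures gain little, because their runs have sublinear length. A measure with geometrically growing runs gains at every scale, alternately in the two coordinates. The main difficulty is to make the perturbation $C^r$. We do so by passing the information from one coordinate to the other and back.

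Non-invariant measures that oscillate on a geometric time scale come from [DS]. The use of complementary blocks of digits in two coordinates goes back to Besicovitch and Moran [BM].

## 2. Preliminaries

We write $|\cdot|$ for the maximum norm on $\mathbb R^2$ and $\sigma$ for the shift. Besides the mass distribution principle, we use two standard facts.

**Covering.** Let $b>1$. If $E_p$ is covered by $O(e^{hp})$ sets of diameter $O(b^{-p})$, then the set of points lying in $E_p$ for all large $p$ has Hausdorff dimension at most $h/\log b$.

**Whitney extension** [St, Ch. VI, Theorem 4]. Let $\rho>r\ge1$ and let $F\subset\mathbb R^2$ be closed. Suppose $g:F\to\mathbb R^2$ satisfies $|g|\le\delta$ and $|g(z)-g(z')|\le\delta|z-z'|^\rho$. Then $g$ extends to $\mathbb R^2$ with $C^r$ norm at most $C\delta$, where $C$ does not depend on $F$. This is the case of the cited theorem in which all prescribed derivatives of positive order are zero.

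**Lemma 1.** Let $f$ be expanding, let $\Sigma$ be a full shift, and let $\pi:\Sigma\to\mathbb T^2$ be a continuous injection with $f\pi=\pi\sigma$. Then $K=\pi(\Sigma)$ is a full-shift repeller.

*Proof.* There are $\delta_0>0$ and $\kappa'>1$ such that $d(fz,fz')\ge\kappa'd(z,z')$ whenever $d(z,z')<\delta_0$. Given $z$, let $\pi(a\omega)$ be a point of $K$ nearest to $z$, where $a$ is a letter. Let $\pi(\omega')$ be a point of $K$ nearest to $fz$.

If $d(z,K)$ is small, then $\pi(\omega)$ and $\pi(\omega')$ are both close to $fz$. By uniform continuity of $\pi$ and $\pi^{-1}$, we then have $d(z,\pi(a\omega'))<\delta_0$. Hence
$$d(fz,K)=d(fz,f\pi(a\omega'))\ge\kappa'd(z,K).$$
So an orbit that stays close to $K$ lies in $K$. ∎

## 3. The construction

### Parameters

Fix $\gamma>r$. Put $m=\lceil\gamma\rceil\ge2$ and $G=m^2$. Choose an integer $q\ge m+1$, and then an integer $\Lambda\ge2$. Put
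$$H=\Lambda^2,\quad L=\Lambda^3,\quad M=qL,\quad J=H+G+m(1+G\Lambda),\quad b=2^{q+4}.$$
We take $\Lambda$ so large that $J\le L$. In particular $H+1\le L$ and $\gamma\le L$. Finally, fix a set $\mathcal N$ of positive integers.

### Letters and runs

The alphabet is $\mathcal A=\{1,2\}\times\{0,1\}^M$, and $\Sigma$ is the set of sequences $\omega=\omega_0\omega_1\cdots$ over $\mathcal A$. A letter $a$ thus has a *type* $\tau(a)\in\{1,2\}$ and $M$ *bits*. We also group these bits into $L$ *bytes* of $q$ bits each, read as integers in $[0,2^q)$.

Split $\omega$ into *runs*, the maximal blocks of letters of one type, numbered $0,1,2,\dots$. Run $i$ starts at time $t_i$ and has length $n_i$. There may be a last, infinite run.

List the bytes of a finite run $i$ **backwards** as
$$z_i(0),\dots,z_i(Ln_i-1):$$
first the $L$ bytes of its last letter, then those of the preceding letter, and so on. Call run $i$ *active* if $i\ge1$ and $n_i\in\mathcal N$.

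### The array of a sequence

To $\omega$ we attach an array with two rows, called coordinates $j=1,2$, and with positions $p=0,1,2,\dots$. Each position of each coordinate holds a triple (type, bit, byte).

Put $\chi_j(a)=M$ if $\tau(a)=j$, and $\chi_j(a)=1$ otherwise. In coordinate $j$, the letters $\omega_0,\omega_1,\dots$ occupy consecutive blocks of $\chi_j(\omega_0),\chi_j(\omega_1),\dots$ positions. Every position shows the type of the letter occupying it. A letter of type $j$ writes its $M$ bits in its $M$ positions. A letter of the other type writes the bit $0$.

If run $i$ has type $j$, its *field* is the block of $Mn_i$ positions that it occupies in coordinate $j$. Let $F_i\ge t_i$ be the first position of the field. Position $F_i+u$ is said to have *offset* $u$.

All bytes in the array are $0$, except for the following *entries*, made in the field of each active run $i$.

- **(E1)** The byte $1$, called the *flag*, at offset $mn_i$.
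- **(E2)** The byte $z_{i-1}(\beta)$ at offset $Gn_i+\beta$, for $0\le\beta<\min(Ln_{i-1},Hn_i)$.
- **(E3)** Only if run $i+1$ is also active and $n_{i+1}=\Lambda n_i$: the byte $z_i(\beta)$ at offset $Jn_i+\lceil\gamma\beta\rceil$, for $0\le\beta<Ln_i$.

These offsets are distinct, because $m<G$, $G+H\le J$ and $\gamma>1$. They lie in the field, because $J+mL\le M$. The flag is the first nonzero byte of an active field.

### The embedding

Encode the triple at position $p$ of coordinate $j$ by the digit
$$d_j(p)=(2\cdot\text{type}-1)+4\cdot\text{bit}+8\cdot\text{byte}.$$
Distinct triples give distinct odd integers in $(0,b/2)$. Define
$$\pi(\omega)=\Big(\sum_{p\ge0}d_1(p)b^{-p-1},\ \sum_{p\ge0}d_2(p)b^{-p-1}\Big),\qquad K=\pi(\Sigma)\subset[1/b,1/2]^2 .$$

The array determines $\omega$, letter by letter. If $D$ is the first position at which the arrays of $\omega\neq\omega'$ differ in some coordinate, then
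$$b^{-D-1}\le|\pi(\omega)-\pi(\omega')|\le b^{-D}.\tag{1}$$
So $\pi$ is injective.

An entry at a position $\le p$ lies in the field of a run with $t_i\le p$ and $n_i\le p$. Hence the array up to position $p$ depends only on $\omega_0,\dots,\omega_{(\Lambda+2)p}$, and $\pi$ is continuous.

### The unperturbed map

Let $A_a=\operatorname{diag}(b^{-\chi_1(a)},b^{-\chi_2(a)})$ and $S_a(z)=A_az+v_a$. Here the $j$-th coordinate of $v_a$ is the base-$b$ fraction whose $\chi_j(a)$ digits encode the type and bits written by $a$, with zero bytes. If $\mathcal N=\emptyset$, then $K$ is the self-affine carpet generated by the maps $S_a$.

Write $Q_a=S_a([0,1]^2)=I_{1,a}\times I_{2,a}$. For fixed $j$, two intervals $I_{j,a}\subset(0,1)$ either coincide or are at least $b^{-M}$ apart. Rectangles $Q_a$ of distinct letters are at least $b^{-M}$ apart. Since run $0$ is never active, $\pi(a\omega)\in Q_a$ for every choice of $\mathcal N$.

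Let $g_j$ be a $C^\infty$ expanding circle map that agrees mod $1$, near each $I_{j,a}$, with the increasing affine map of $I_{j,a}$ onto $[0,1]$. Such a map exists: each complementary arc has length less than $1$, so on it we can choose a smooth derivative that exceeds $1$, matches the prescribed slopes near the ends, and has integral $1$. Then $f_0=g_1\times g_2$ is expanding and equals $S_a^{-1}$ on $Q_a$.

## 4. Smoothness

**Proposition 2.** If $n_*=\min\mathcal N$ is large enough, there is a $C^r$ expanding map $f$ of $\mathbb T^2$ with $f\pi=\pi\sigma$. In particular, $K$ is a full-shift repeller of $f$.

We first compare the arrays of $\omega$ and $a\omega$. Below, $n_0,n_1,z_0$ and the numbering of runs refer to $\omega$.

To obtain the array of $a\omega$, shift coordinate $j$ of the array of $\omega$ by $\chi_j(a)$, and fill the vacated positions with the type and bits of $a$. Every old entry survives, because bytes are numbered backwards. There are also some *new entries*, all in coordinate $3-\tau(a)$. By (E1)–(E3), the following list is complete.

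*Case $\tau(a)=\tau(\omega_0)$.* Run $0$ gains a letter. If run $1$ is active, we get:

- **(N1)** bytes of $a$ at positions $1+n_0+Gn_1+\beta$, for $Ln_0\le\beta<\min(L(n_0+1),Hn_1)$.

*Case $\tau(a)\ne\tau(\omega_0)$.* Run $0$ is no longer the initial run. If $n_0\in\mathcal N$, we get:

- **(N2)** a flag at position $1+mn_0$, and bytes of $a$ at positions $1+Gn_0+\beta$, for $0\le\beta<\min(L,Hn_0)$;
- **(N3)** if also run $1$ is active and $n_1=\Lambda n_0$, the byte $z_0(\beta)$ at position $1+Jn_0+\lceil\gamma\beta\rceil$, for $0\le\beta<Ln_0$.

Therefore
$$\pi(a\omega)=S_a(\pi(\omega))+e_a(\omega),\tag{2}$$
where a new entry with value $z$ at position $p$ contributes $8zb^{-p-1}$ to coordinate $3-\tau(a)$ of $e_a(\omega)$.

The key point is that a new entry at position $p$ is determined by $a$ and by the array of $\omega$ up to position $p/\gamma$. Primed quantities below refer to $\omega'$.

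**Lemma 3.** Suppose the arrays of $\omega$ and $\omega'$ agree in both coordinates at all positions $\le T$, where $T\ge0$. Then $\tau(\omega_0)=\tau(\omega_0')$, and:

1. If $n_0\le T$, then $n_0'=n_0$.
2. If run $1$ of $\omega$ is active and $n_0+mn_1\le T$, then run $1$ of $\omega'$ is active and $n_1'=n_1$.
3. If run $1$ of $\omega$ is active, $0\le\beta<\min(Ln_0,Hn_1)$ and $n_0+Gn_1+\beta\le T$, then $z_0'(\beta)=z_0(\beta)$.

*Proof.* Position $0$ shows the type $j$ of the first letter. In coordinate $3-j$, the first position showing the other type is $n_0$. This proves part 1.

In part 2, the field of run $1$ starts at position $n_0$ of coordinate $3-j$ in both arrays. The positions $n_0,\dots,n_0+mn_1$ all show type $3-j$, so they lie in this field for $\omega'$ as well. The first nonzero byte among them has offset $mn_1$. Hence run $1$ of $\omega'$ is active and this byte is its flag, which gives $n_1'=n_1$.

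Part 3 follows from parts 1 and 2 and from (E2). ∎

**Lemma 4.** For all $a,\omega,\omega'$,
$$|e_a(\omega)-e_a(\omega')|\le b^\gamma|\pi(\omega)-\pi(\omega')|^\gamma .$$

*Proof.* Assume $\omega\ne\omega'$, and let $D$ be as in (1). Consider a new entry for $(a,\omega)$ at a position $p<\gamma D$. Lemma 3 applies with $T=p/\gamma$. We claim that $(a,\omega')$ has the same new entry.

- An entry (N1) is determined by $a,n_0,n_1$. Here $p\ge Ln_0+Gn_1\ge\gamma(n_0+mn_1)$, so parts 1 and 2 apply.
- An entry (N2) is determined by $a,n_0$. Here $p\ge mn_0\ge\gamma n_0$, so part 1 applies.
- An entry (N3) is determined by $n_0,n_1,z_0(\beta)$. Here $\beta<Ln_0=Hn_1$ and
$$p\ge m(1+G\Lambda)n_0+\gamma\beta\ge\gamma(n_0+Gn_1+\beta),$$
so parts 1–3 apply.

This proves the claim. By symmetry, the new entries for $\omega$ and $\omega'$ coincide at all positions $p<\gamma D$. Hence
$$|e_a(\omega)-e_a(\omega')|\le\sum_{p\ge\gamma D}\tfrac b2\, b^{-p-1}\le b^{-\gamma D},$$
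and (1) finishes the proof. ∎

*Proof of Proposition 2.* Every new entry has position at least $n_*$, so the coordinates of $e_a$ lie in $[0,b^{-n_*}]$. Fix $\rho\in(r,\gamma)$. Interpolating this bound with Lemma 4 gives
$$|e_a|\le\delta,\qquad|e_a(\omega)-e_a(\omega')|\le\delta\,|\pi(\omega)-\pi(\omega')|^\rho,\tag{3}$$
where $\delta=b^{\rho-n_*(1-\rho/\gamma)}$.

Take $n_*$ so large that $\delta\le b^{-M}/2$. Since $\rho>1$ and $\operatorname{diam}K\le1$, (2) and (3) give
$$|\pi(a\omega)-\pi(a\omega')|\ge\tfrac12b^{-M}|\pi(\omega)-\pi(\omega')|.\tag{4}$$

Define $g:K\to\mathbb R^2$ by $g(\pi(a\omega))=-A_a^{-1}e_a(\omega)$. Then
$$|g|\le C\delta,\qquad |g(z)-g(z')|\le C\delta|z-z'|^\rho\qquad(z,z'\in K),$$
with $C$ independent of $\mathcal N$. For points in the same $Q_a$, this follows from (3) and (4). For other pairs, it follows from $|z-z'|\ge b^{-M}$.

Extend $g$ by Whitney's theorem. Multiply the extension by a fixed smooth cutoff, supported in $(0,1)^2$ and equal to $1$ on $[1/b,1/2]^2$. This gives a function $\tilde g$ on $\mathbb T^2$ with $\|\tilde g\|_{C^r}=O(\delta)$.

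Put $f=f_0+\tilde g$. For large $n_*$, the map $f$ is expanding. By (2),
$$f(\pi(a\omega))=\pi(\omega)+A_a^{-1}e_a(\omega)-A_a^{-1}e_a(\omega)=\pi(\omega).$$
Lemma 1 completes the proof. ∎

## 5. Proofs of Theorems A and B

The *$p$-pattern* of $\omega$ is its array restricted to the positions $<p$ of both coordinates. By (1), points with the same $p$-pattern are at most $b^{-p}$ apart. Points with different $p$-patterns are at least $b^{-p}$ apart.

**Lemma 5.** Let $p,\ell$ be positive integers. Consider the sequences in which every entry at a position $<p$ lies in the field of a run of length at most $\ell$. These sequences have at most $2^{8(p+M\ell)}$ different $p$-patterns.

*Proof.* Put $p'=p+M\ell$ and fix a coordinate $j$. Record the types and bits at all positions $<p'$. There are at most $2^{2p'}$ possible records.

The fields in coordinate $j$ are the maximal blocks of positions showing type $j$. Call a field *complete* if the position following it is $<p'$. The record determines the complete fields. By hypothesis, every entry at a position $<p$ lies in one of them.

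In a field of length $Mn$, the offsets that can carry an entry lie in a set determined by $n$, of size at most $1+Hn+Ln\le2Ln$. The bytes at these offsets amount to at most $2qLn=2Mn$ bits. The complete fields have total length at most $p'$, so there are at most $2^{2p'}$ choices for their bytes.

Each coordinate therefore has at most $2^{4p'}$ possibilities. ∎

**Lemma 6.** Let $\mu$ be a $\sigma$-invariant probability measure. For $\mu$-almost every $\omega$, either $\omega$ is a single infinite run, or all its runs are finite and $n_i/t_i\to0$.

*Proof.* Let $V=\{\omega:\tau(\omega_0)\ne\tau(\omega_1)\}$. By Birkhoff's theorem, the frequency of visits to $V$ exists almost everywhere. Where it is positive, $t_i/i$ has a finite positive limit, so $n_i/t_i\to0$.

The set $W$ where the frequency is zero is invariant, and $\mu(V\cap W)$ equals the integral of the frequency over $W$, which is $0$. So almost every point of $W$ never visits $V$. ∎

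**Proposition 7.** For every $\mathcal N$ and every $\sigma$-invariant probability measure $\mu$,
$$\dim_H\pi_*\mu\le\frac8{q+4}.$$

*Proof.* Fix $\theta>0$. Let $\Sigma_p$ be the set of sequences in which every active run with $t_i<p$ has $n_i\le\lceil\theta p\rceil$. By Lemma 6, almost every $\omega$ lies in $\Sigma_p$ for all large $p$.

Since $F_i\ge t_i$, Lemma 5 applies to $\Sigma_p$. So $\pi(\Sigma_p)$ is covered by $O(2^{8(1+M\theta)p})$ sets of diameter at most $b^{-p}$. Hence $\dim_H\pi_*\mu\le8(1+M\theta)/(q+4)$. Let $\theta\to0$. ∎

**Proposition 8.** Let $\mathcal N=\{n:n\ge n_*\}$ and $C_0=2q+2+G+m+mG$. If $\Lambda>C_0$, then
$$\dim_HK\ge\frac1\gamma\cdot\frac q{q+4}\Big(1-\frac{C_0}\Lambda\Big).$$

*Proof.* Fix the types so that $n_i=\Lambda^i$ for all $i\geq 0$. Choose all bits independently and uniformly, and let $\nu$ be the law of the resulting sequence. The bytes of its letters are independent and uniform.

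Let $i$ be large, so that runs $i$ and $i+1$ are active. Put
$$B=\Lambda^{i+2}=Ln_{i-1}=Hn_i.$$
In the coordinate containing the field of run $i$, the runs $i-2,i-4,\dots$ occupy $M$ positions per letter. The runs $i-1,i-3,\dots$ occupy one position per letter. Thus
$$F_i\le2M\Lambda^{i-2}+2\Lambda^{i-1}\le(2q+1)\Lambda^{i+1}.$$

By (E2) and (E3), this field contains all $B$ bytes of run $i-1$, followed by all $\Lambda B$ bytes of run $i$. Number these bytes $k=0,1,\dots$ in order. Byte $k<B$ has offset $Gn_i+k$. Byte $k=B+\beta$ has offset $(J-H)n_i+B+\lceil\gamma\beta\rceil$. In both cases its position is less than $E+\gamma k$, where
$$E=F_i+(J-H)n_i+1\le C_0\Lambda^{i+1}=C_0B/\Lambda .$$

Now let $B\le p<\Lambda B$. The number of these bytes lying at positions $<p$ is at least
$$\frac{p-E}\gamma\ge\Big(1-\frac{C_0}\Lambda\Big)\frac p\gamma .$$
So every $p$-pattern has $\nu$-measure at most $2^{-q(1-C_0/\Lambda)p/\gamma}$.

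As $i$ varies, the ranges $[B,\Lambda B)$ cover all large $p$. A set of diameter less than $b^{-p}$ contains points of at most one $p$-pattern. The mass distribution principle, applied to $\pi_*\nu$, gives the claim. ∎

*Proof of Theorem A.* Choose $\gamma$ close to $r$, then $q$ large, then $\Lambda$ large. The constant $C_0$ does not depend on $\Lambda$. We can therefore make $8/(q+4)<\varepsilon$ and make the bound in Proposition 8 exceed $1/r-\varepsilon$. Finally take $\mathcal N=\{n:n\ge n_*\}$ with $n_*$ as in Proposition 2. Every invariant measure on $K$ has the form $\pi_*\mu$ with $\mu$ shift-invariant, so Propositions 7 and 8 give the theorem. ∎

*Proof of Theorem B.* Take $\mathcal N=\{N_1,N_2,\dots\}$, with $N_1=n_*\ge2$ and $N_{k+1}=N_k^2$.

Let $p=N_{k+1}$. The field of a run of length at least $p$ has no entry at a position $<p$. So Lemma 5, with $\ell=N_k=\sqrt p$, applies to every sequence. Letting $k\to\infty$ gives
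$$\underline{\dim}_BK\le\frac8{q+4}.$$

Next let $n\in\mathcal N$, and consider sequences with $n_0=n_1=n$. Then $F_1=n$. By (E2), $Hn$ freely chosen bytes of run $0$ appear at positions less than $p=(1+G+H)n$. Thus $K$ contains $2^{qHn}$ points that are $b^{-p}$-separated, and
$$\overline{\dim}_BK\ge\frac q{q+4}\cdot\frac H{1+G+H}.$$
Choose $q$ large, then $\Lambda$ large, then $n_*$ as in Proposition 2. ∎

## 6. Proof of Theorem D

Take $\mathcal N=\emptyset$, so that $f_0\pi=\pi\sigma$. Let $Z_0\subset\Sigma$ consist of the sequences with $n_1<n_2<\cdots$, where a last infinite run is allowed and $n_0$ is unrestricted. This set is closed and $\sigma Z_0=Z_0$. Put $Z=\pi(Z_0)$.

In every sequence of $Z_0$, changes of type have frequency zero. By the proof of Lemma 6, invariant measures on $Z_0$ are carried by the sequences of constant type. These have at most $2\cdot2^p$ different $p$-patterns. Hence
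$$\dim_DZ\le\frac1{q+4}.$$

Now fix the types so that $n_i=i+1$, and choose the bits independently and uniformly. Each type has frequency $1/2$. So the first $p$ positions of each coordinate show $(M/(M+1)+o(1))p$ random bits. The two coordinates show bits of different letters. By the mass distribution principle,
$$\dim_HZ\ge\frac{2M}{M+1}\cdot\frac1{q+4}.$$
For large $M$ this proves the theorem with $C^\infty$ maps $g_1,g_2$.

To obtain analytic maps, choose real-analytic $\tilde g_j$ that are $C^1$-close to $g_j$. By structural stability of expanding maps [Sh], there are homeomorphisms $h_j$, close to the identity, with $h_jg_j=\tilde g_jh_j$. The ratio $\log\tilde g_j'(h_jx)/\log g_j'(x)$ is then uniformly close to $1$.

Iterate a short arc $I\ni x$ until its image first exceeds a fixed small length, say at time $n$. Bounded distortion gives
$$|I|\asymp1/(g_j^n)'(x),\qquad|h_jI|\asymp1/(\tilde g_j^n)'(h_jx).$$
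Hence $h_j$ and $h_j^{-1}$ are Hölder, with exponents as close to $1$ as we wish. The conjugacy $h_1\times h_2$ therefore changes the dimensions of all sets and measures by factors close to $1$. The strict inequality persists for $(h_1\times h_2)(Z)$. ∎

## 7. Proof of Theorem C

Here too, information is copied from one coordinate to the other. The delay is now superlinear, which makes the map $C^\infty$. The notation of this section is independent of Sections 3–6.

### The map

Let $\Sigma$ be the full shift on $\{0,1\}$, and put
$$Y(\omega)=\sum_{t\ge0}(1+2\omega_t)9^{-t-1}.$$
A *$k$-block* is a word $10^k1w$ with $w\in\{0,1\}^{k^2}$. Its length is $N_k=k^2+k+2$. If $\omega$ begins with this block, put
$$e_k(\omega)=3^{-k^3}\sum_{i=1}^{k^2}w_i3^{-i}.$$
If $\omega$ begins with no $k$-block, put $e_k(\omega)=0$.

The function $Y$ maps the cylinders of length $N$ into intervals of length $9^{-N}$ that are at least $9^{-N}$ apart. Using rescaled bump functions, we obtain $\varphi_k\in C^\infty(\mathbb T)$ with
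$$\varphi_k\circ Y=e_k,\qquad\|\varphi_k\|_{C^l}\le C_l\,3^{-k^3}9^{lN_k}\quad\text{for every }l.$$
These bounds are summable in $k$. So for any $\theta_k\in[0,1]$, the function $\varphi=\sum_{k\ge k_0}\theta_k\varphi_k$ is $C^\infty$. It tends to $0$ in $C^\infty$ as $k_0\to\infty$, uniformly in $(\theta_k)$.

Put $e=\varphi\circ Y$ and
$$X(\omega)=\sum_{t\ge0}3^{-t-1}e(\sigma^t\omega),\qquad\pi=(X,Y),\qquad K=\pi(\Sigma).$$
For large $k_0$, the map $f(x,y)=(3x-\varphi(y),9y)$ is expanding and $K\subset[0,\frac14]\times[\frac18,\frac38]$. Since $3X-e=X\circ\sigma$, we have $f\pi=\pi\sigma$. By Lemma 1, $K$ is a full-shift repeller. Write $s_*=\log2/\log3$.

### Every ergodic measure has dimension less than $s_*$

If $\omega,\omega'$ share their first $n$ letters, then $|e(\sigma^t\omega)-e(\sigma^t\omega')|=O(9^{t-n})$ for $t<n$. So $\pi$ maps cylinders of length $n$ to sets of diameter $O(3^{-n})$. This gives $\dim_HK\le s_*$.

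By the Shannon–McMillan–Breiman theorem, it also gives $\dim_H\pi_*\mu\le h(\mu)/\log3$ for ergodic $\mu$. This bound is less than $s_*$ unless $\mu$ is the uniform Bernoulli measure $\lambda$.

To treat $\lambda$, let $\mathcal P$ be the partition of $\Sigma$ into the cylinders of all $k$-blocks with $k\ge k_0$, together with the remainder $R$. The function $e$ is constant on each atom. The entropy of $\mathcal P$ is
$$H_\lambda(\mathcal P)=\sum_{k\ge k_0}2^{-k-2}N_k\log2-\lambda(R)\log\lambda(R),$$
which tends to $0$ as $k_0\to\infty$. Take $k_0$ so large that it is less than $\frac14\log2$.

By Birkhoff's theorem, for $\lambda$-almost every $\omega$ and all large $n$, the atoms $P_t\ni\sigma^t\omega$ satisfy $\prod_{t<n}\lambda(P_t)\ge2^{-n/4}$. These products sum to $1$ over all itineraries $(P_0,\dots,P_{n-1})$. So at most $2^{n/4}$ itineraries satisfy the inequality.

The itinerary determines $X$ to within $3^{-n}$. The first $\lceil n/2\rceil$ letters determine $Y$ to within $3^{-n}$. The covering fact of Section 2 now gives $\dim_H\pi_*\lambda\le\frac34s_*$.

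### The supremum is $s_*$

Choose the $\theta_k$ independently and uniformly in $[0,1]$. We use Kaufman's energy argument [Ka].

Let $\nu_k$ be the law of an infinite concatenation of independent $k$-blocks, where $w$ is uniform among the $2^{k^2-k}$ words with $w_i=1$ whenever $k\mid i$. In such a concatenation, the word $10^k1$ occurs only at the starts of the blocks.

Write $X=\theta_kX_k+X'$, where $X_k=\sum_t3^{-t-1}e_k\circ\sigma^t$ and $X'$ does not depend on $\theta_k$. If the successive blocks have words $w^{(0)},w^{(1)},\dots$, then
$$X_k=3^{-k^3-1}\sum_{n\ge0}\sum_{i=1}^{k^2}w_i^{(n)}3^{-nN_k-i}.$$
This is a ternary expansion with digits $0$ and $1$. So if two concatenations first differ in block $n$, their values of $X_k$ differ by at least $c_k3^{-nN_k}$, where $c_k>0$.

For $0<s<1$ and $\alpha\neq0$ we have $\int_0^1|\theta\alpha+\alpha'|^{-s}d\theta\le C_s|\alpha|^{-s}$, uniformly in $\alpha'$. Therefore
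$$\mathbb E\iint\frac{d\nu_k(\omega)\,d\nu_k(\omega')}{|X(\omega)-X(\omega')|^s}\le C_{k,s}\sum_{n\ge0}2^{-n(k^2-k)}3^{snN_k}.$$
The sum is finite when $s<s_k:=s_*(k^2-k)/N_k$.

Fix $(\theta_k)$ for which these energies are finite for all $k\ge k_0$ and all rational $s\in(0,s_k)$. Almost every choice has this property. Then $\pi_*\nu_k$ gives zero mass to every set of dimension less than $s_k$.

The measure $\nu_k$ is invariant and ergodic for $\sigma^{N_k}$. Hence $\mu_k=N_k^{-1}\sum_{t<N_k}\sigma^t_*\nu_k$ is invariant and ergodic for $\sigma$. Since $\mu_k\ge\nu_k/N_k$, we get $\dim_H\pi_*\mu_k\ge s_k$. As $s_k\to s_*$, both $\dim_HK$ and the supremum over ergodic measures equal $s_*$. We showed above that no ergodic measure attains this value. ∎

## References

[Ban] A. Banaji, *Self-affine sets with distinct lower and upper box dimensions*, arXiv:2612.11237.

[Bar] K. Barański, *Hausdorff dimension of the limit sets of some planar geometric constructions*, Adv. Math. 210 (2007), 215–245.

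[BF] J. Barral and D.-J. Feng, *Non-uniqueness of ergodic measures with full Hausdorff dimension on a Gatzouras–Lalley carpet*, Nonlinearity 24 (2011), 2563–2567.

[BM] A. S. Besicovitch and P. A. P. Moran, *The measure of product and cylinder sets*, J. London Math. Soc. 20 (1945), 110–120.

[DS] T. Das and D. Simmons, *The Hausdorff and dynamical dimensions of self-affine sponges: a dimension gap result*, Invent. Math. 210 (2017), 85–134.

[GP] D. Gatzouras and Y. Peres, *Invariant measures of full dimension for some expanding maps*, Ergodic Theory Dynam. Systems 17 (1997), 147–167.

[J] N. Jurga, *Nonexistence of the box dimension for dynamically invariant sets*, Anal. PDE 16 (2023), 2385–2399.

[Ka] R. Kaufman, *On Hausdorff dimension of projections*, Mathematika 15 (1968), 153–155.

[KP] R. Kenyon and Y. Peres, *Measures of full dimension on affine-invariant sets*, Ergodic Theory Dynam. Systems 16 (1996), 307–323.

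[LG] S. P. Lalley and D. Gatzouras, *Hausdorff and box dimensions of certain self-affine fractals*, Indiana Univ. Math. J. 41 (1992), 533–568.

[LPTX] J. Li, W. Pan, Y. Tong and D. Xu, *Dimensions of surface repellers and attractors of non-linear planar IFSs*, arXiv:2608.30744.

[Lu] N. Luzia, *Measure of full dimension for some nonconformal repellers*, Discrete Contin. Dyn. Syst. 26 (2010), 291–302.

[Sh] M. Shub, *Endomorphisms of compact differentiable manifolds*, Amer. J. Math. 91 (1969), 175–199.

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.
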